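\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\gm}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\lm}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\z}{\zeta}
\newcommand{\pl}{\partial}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\capa}{\operatorname{cap}}

\title[The Wiener criterion for a doubly nonlinear equation]{On the Wiener criterion for signed solutions to a doubly nonlinear equation: the sharp range}
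\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when Wiener's test decides the continuity, at the lateral boundary, of possibly sign-changing solutions to the class of equations with measurable coefficients modeled on
\[
\pl_t\big(|u|^{q-1}u\big)-\Delta_pu=0,\qquad p>1,\quad q>0 .
\]
It does so if and only if $p>\frac{2N}{N+1}$, whatever the value of $q$. For $1<p\le\frac{2N}{N+1}$ the test fails, already for the parabolic $p$-Laplacian with a continuous scalar coefficient arbitrarily close to one. For $p>\frac{2N}{N+1}$ it holds even at those exponents for which bounded solutions can be discontinuous in the interior.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

This note deals with the boundary behavior of weak solutions to doubly nonlinear parabolic equations modeled on
\begin{equation}\label{model}
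\pl_t\big(|u|^{q-1}u\big)-\dvg\big(|Du|^{p-2}Du\big)=0\quad\text{in }E_T:=E\times(0,T].
\end{equation}
Here $p>1$, $q>0$, and $E$ is a bounded open subset of $\rr^N$, $N\ge2$. The interior theory begun in \cite{BDL,BDLS,LS} has recently been completed in \cite{CHSSY,Sk26,CHSL}. At the lateral boundary $S_T:=\pl E\times(0,T]$, continuity was obtained in \cite[Theorem~1.3]{BDLS} for $p>2$ and $0<q<p-1$, provided the complement of $E$ has positive measure density.

For elliptic equations the right condition is Wiener's, and it does not depend on the coefficients. We ask whether the same is true here. The answer is yes precisely when $p>\frac{2N}{N+1}$.

We write $\beta(u):=|u|^{q-1}u$ and study the problem
\begin{equation}\label{eq}
\pl_t\beta(u)-\dvg\mathbf A(x,t,u,Du)=0\quad\text{in }E_T,\qquad u=g\quad\text{on }S_T .
\end{equation}
The Carath\'eodory field $\mathbf A$ is only required to satisfy, with positive constants $C_o$ and $C_1$,
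\begin{equation}\label{structure}
\mathbf A(x,t,u,\xi)\cdot\xi\ge C_o|\xi|^p,\qquad|\mathbf A(x,t,u,\xi)|\le C_1|\xi|^{p-1}.
\end{equation}
The datum $g$ belongs to $C(\overline{E_T})\cap L^p(0,T;W^{1,p}(E))$. The numbers $\{p,q,N,C_o,C_1\}$ are called the \emph{data}. For $x_o\in\pl E$ put
\[
\dl(\rho):=\rho^{p-N}\capa_p\big(\overline B_\rho(x_o)\setminus E,\,B_{2\rho}(x_o)\big),
\]
where $\capa_p$ is the elliptic condenser capacity. Wiener's condition reads
\begin{equation}\tag{\textbf W}\label{W}
\int_0^1\dl(\rho)^{\frac1{p-1}}\,\frac{\mathrm d\rho}\rho=\infty .
\end{equation}
We say that $u$ \emph{attains its datum} at $(x_o,t_o)\in S_T$ if the essential limit of $u(x,t)$, as $E_T\ni(x,t)\to(x_o,t_o)$, equals $g(x_o,t_o)$.

\subsection{The Super-critical Range}

\begin{theorem}\label{T1}
Let $p>\frac{2N}{N+1}$ and $q>0$, and suppose that $x_o\in\pl E$ satisfies \eqref{W}. Then every bounded weak solution to \eqref{eq}--\eqref{structure} attains its datum at $(x_o,t_o)$ for every $t_o\in(0,T]$. The rate of convergence is determined by the data, $\|u\|_\infty$, $g$, $t_o$ and the function $\dl(\cdot)$.
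\end{theorem}

\begin{remark}
No upper bound is placed on $q$. Thus Theorem~\ref{T1} covers the range $2<p<N$, $q>\frac{N(p-1)}{N-p}$, in which bounded solutions may be discontinuous at interior points \cite[Theorem~1.2]{CHSL}.
\end{remark}

\subsection{The Critical and Sub-critical Range}
For the remaining values of $p$ the statement is false, even for equations of the form
\begin{equation}\label{scalar}
\pl_t\beta(u)-\dvg\big(a(x,t)|Du|^{p-2}Du\big)=0 .
\end{equation}

\begin{theorem}\label{T2}
Let $1<p\le\frac{2N}{N+1}$, $q>0$ and $\epsilon\in(0,1)$. There exist a bounded open set $E$, a point $x_o\in\pl E$ satisfying \eqref{W}, a time $t_o\in(0,T)$, a smooth datum $g$, a measurable coefficient with $|a-1|\le\epsilon$, and a bounded weak solution to \eqref{scalar} with $u=g$ on $S_T$, which does not attain its datum at $(x_o,t_o)$. Moreover:
\begin{itemize}
\item[(i)] If $q=1$, the coefficient $a$ can be taken continuous in $\rr^{N+1}$.
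\item[(ii)] If $p<\frac{2N}{N+1}$ and $d>0$ is arbitrary, one can arrange that $\int_0^1\dl(\rho)^d\,\frac{\mathrm d\rho}\rho=\infty$. In this case $a$ lies between two positive constants depending on $N$, $p$ and $d$.
\end{itemize}
\end{theorem}

Call $x_o$ \emph{regular} if every bounded weak solution of every problem \eqref{eq}--\eqref{structure} attains its datum on $\{x_o\}\times(0,T]$. If \eqref{W} fails, then by \cite{KM} some bounded $p$-harmonic function with smooth boundary values does not attain them at $x_o$. Such a function is a stationary solution of \eqref{model}. This gives the following classification.

\begin{corollary}\label{C}
Let $p>1$ and $q>0$. Condition \eqref{W} characterizes the regular boundary points of all bounded open sets if and only if $p>\frac{2N}{N+1}$.
\end{corollary}

A density condition, on the other hand, is sufficient for all exponents.

\begin{theorem}\label{T3}
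Let $p>1$ and $q>0$. If $\limsup_{\rho\downarrow0}\dl(\rho)>0$, then $x_o$ is regular.
\end{theorem}

\subsection{Novelty and Significance}
For elliptic equations of $p$-Laplacian type, sufficiency of \eqref{W} goes back to Maz'ya \cite{Ma}, and necessity was proved by Kilpel\"ainen and Mal\'y \cite{KM}. For the parabolic $p$-Laplacian itself, \eqref{W} characterizes regular lateral points for \emph{every} $p>1$, as shown with barriers in \cite{KL,BBGP}. See \cite{AP} for recent work on this equation, and \cite{BBGS} for non-negative solutions to the porous medium equation.

With measurable coefficients and $q=1$, sufficiency is due to Ziemer \cite{Zi} for $p=2$, and to Skrypnik \cite{Sk1,Sk2} for $p>2$ and $\frac{2N}{N+1}<p<2$. Quantitative versions are in \cite{GL1,GLL}. For $1<p\le\frac{2N}{N+1}$, Gianazza and Liao \cite{GL2} obtained continuity under a stronger condition, in which $\frac1{p-1}$ is replaced by a non-explicit exponent depending on the data. Whether \eqref{W} itself suffices in this range has, to our knowledge, remained open.

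Theorem~\ref{T2} answers this question in the negative, including at the critical value of $p$. By (i), a boundary point that is regular for the parabolic $p$-Laplacian can become irregular under an arbitrarily small continuous perturbation of the coefficient. Hence no test on the domain alone can characterize regularity for each equation of the class. By (ii), the exponent in \cite{GL2} must depend on the ellipticity constants when $p<\frac{2N}{N+1}$. The threshold differs from the interior one: for $q=1$, bounded solutions are H\"older continuous in the interior for every $p>1$.

The mechanism behind the counterexample is storage. Near a small hole of $E$, a slight change of the coefficient in time makes a spherical shell absorb a fraction of the flux that leaves the hole. In the stated range the effects of many shells can be multiplied, which hides the hole for a short time. We hide infinitely many holes at the same instant. Reading off a coefficient from a radial profile is a familiar device; it is used in \cite{CHSL} to produce interior discontinuities.

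Theorem~\ref{T1} extends the sufficiency results above to signed solutions and all $q>0$. Its proof uses energy estimates only. The central step is Lemma~\ref{L:mass}, which follows the mass injected through the boundary from high levels down to low ones. It takes the place of the weak Harnack inequalities used in \cite{GL1,GLL}; cf.~\cite{Ku}. For $q\ge\frac{N(p-1)}{N-p}$ and $p<N$ this step loses a factor near the level $u=0$. We show that the loss is too weak to stop the supremum from passing through zero.

Our results concern the lateral boundary of cylinders. Necessity in Corollary~\ref{C} refers to the class of equations, not to each member separately.

\subsection{Notations and Definitions}
A \emph{weak solution} to \eqref{eq} is a function
\[
u\in C\big(0,T;L^{q+1}(E)\big)\cap L^p\big(0,T;W^{1,p}(E)\big),\qquad u-g\in L^p\big(0,T;W^{1,p}_o(E)\big),
\]
that satisfies the equation in the sense of distributions. No initial datum is prescribed.

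We write $s\wedge k:=\min\{s,k\}$, $q_-:=\min\{1,q\}$ and $q_+:=\max\{1,q\}$. The letters $\gm$ and $c$ stand for large and small positive constants, which depend only on the data unless more is indicated. The relation $\simeq$ means equality up to such constants.

If $p<N$, we set $\kappa:=\frac N{N-p}$. If $p\ge N$, we fix any $\kappa>1$ with $\kappa(p-1)>q_+$. In either case $W^{1,p}$ embeds into $L^{\kappa p}$ on balls, and
\[
\kappa(p-1)>1\quad\Longleftrightarrow\quad p>\tfrac{2N}{N+1}.
\]

\section{Energy Estimates}

For $\mu\in\rr$ and $s\ge0$ let $b_\mu(s):=\beta(\mu)-\beta(\mu-s)$. Since $|\beta(s)-\beta(s')|\simeq|s-s'|(|s|+|s'|)^{q-1}$, we have
\begin{equation}\label{bmu}
b_\mu(s)\simeq s\,(s+|\mu|)^{q-1}.
\end{equation}
For $0\le s_1<s_2\le k$, the ratio $(|\mu-s_1|+|\mu-s_2|)/(|\mu|+k)$ lies between $\frac{s_2-s_1}{3k}$ and $2$. Hence $b=b_\mu$ satisfies, uniformly in $\mu$,
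\begin{equation}\label{b}
c\Big(\frac{s_2-s_1}k\Big)^{q_+}\le\frac{b(s_2)-b(s_1)}{b(k)}\le\gm\Big(\frac{s_2-s_1}k\Big)^{q_-}.
\end{equation}
From now on, $b$ is any continuous increasing function with $b(0)=0$ that satisfies \eqref{b}.

Let $K>0$, let $B$ be a ball and let $I$ be a time interval. We call $\vp\colon[0,K]\to[0,\infty)$ \emph{admissible} if it is continuous, piecewise $C^1$ and non-increasing, $\vp(K)=0$, and its one-sided derivatives are negative wherever $\vp>0$. We associate with it the function $H(s):=\int_0^s\vp\dd b$.

The class $\cS(b,K)$ in $B\times I$ consists of all $v\in C(I;L^1(B))\cap L^p(I;W^{1,p}(B))$ with $0\le v\le K$ that have the following property. For every admissible $\vp$ and every Lipschitz function $\z=\z(x)\ge0$ vanishing on $\pl B$, the integral $\int H(v)\z^p\dx$ is absolutely continuous in $t$, and
\begin{equation}\label{energy}
\frac{\mathrm d}{\mathrm dt}\int H(v)\z^p\dx\ge c\int|\vp'(v)|\,|Dv|^p\z^p\dx-\gm\int_{\{\vp(v)>0\}}\frac{\vp(v)^p}{|\vp'(v)|^{p-1}}|D\z|^p\dx .
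\end{equation}

\begin{proposition}\label{P:energy}
Let $u$ be a bounded weak solution to \eqref{eq}--\eqref{structure}. Suppose that $u\le\mu$ and $g\le\mu-1$ in $(B\cap E)\times I$. Define $v:=(\mu-u)\wedge1$ in $B\cap E$ and $v:=1$ in $B\setminus E$. Then $v\in\cS(b_\mu,1)$ in $B\times I$. For a.e.~$t\in I$, we have $v(\cdot,t)=1$ quasi-everywhere in $B\setminus E$.
\end{proposition}

\begin{proof}
We have $0\le1-v\le(u-g)_+$ in $B\cap E$. Therefore $(1-v)\z$ and $\vp(v)\z^p$ belong to $W_o^{1,p}(E)$ for a.e.~$t$. This gives the last assertion; see \cite[Chapter~4]{HKM}.

Extend $\vp$ by zero. Since $\vp$ is non-increasing,
\[
\vp(s_2)\big(b(s_2)-b(s_1)\big)\le H(s_2)-H(s_1)\le\vp(s_1)\big(b(s_2)-b(s_1)\big)\qquad\text{for all }s_1,s_2\ge0 .
\]
Take $b=b_\mu$, $s_1=\mu-u(x,t)$ and $s_2=\mu-u(x,t+h)$. Multiply by $\z^p/h$, integrate in $x$ and $t$, use the equation on both outer terms, and let $h\downarrow0$. As in \cite{AL}, this yields
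\[
\frac{\mathrm d}{\mathrm dt}\int H(v)\z^p\dx=\int\mathbf A\cdot\big(|\vp'(v)|\,\z^pDu+p\,\vp(v)\z^{p-1}D\z\big)\dx .
\]
Now \eqref{energy} follows from \eqref{structure} and Young's inequality.
\end{proof}

We say that $v\in\cS(b,K)$ has a \emph{source of strength $\dl$} if $B\supset B_2$ and, for a.e.~$t$, $v(\cdot,t)=K$ quasi-everywhere on a compact set $F\subset\overline B_1$ with $\capa_p(F,B_2)\ge\dl$. Let $f$ be Lipschitz with $f(K)\ge1$, and let $\z$ be a cutoff function in $B_2$ that equals $1$ on $B_1$. Then
\begin{equation}\label{cap}
\int\big|D\big(f(v)\z\big)\big|^p\dx\ge\dl\qquad\text{for a.e.~}t .
\end{equation}

\begin{remark}\label{R:scaling}
The class is preserved by translations and by $(x,t)\mapsto(\rho x,\rho^pt)$. If $0<k\le K$, then $v\wedge k\in\cS(b,k)$. Setting
\[
\theta(k):=b(k)\,k^{1-p},
\]
the function $v(x,\theta(k)t)/k$ belongs to $\cS\big(b(k\,\cdot)/b(k),K/k\big)$. The last two operations preserve the strength of a source. None of the operations changes the constants in \eqref{b} and \eqref{energy}.
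\end{remark}

\section{Preliminary Tools}

In this section $p>1$ and $q>0$ are arbitrary, $v\in\cS(b,K)$, and $0<k\le K$. All balls and time intervals that occur are assumed to lie in $B$ and $I$. The first lemma keeps positivity in measure for a short time.

\begin{lemma}\label{L:time}
There is $\eta\in(0,1)$, depending only on the data, with the following property. If $|\{v(\cdot,t_1)\ge k\}\cap B_\rho|\ge\frac12|B_\rho|$, then
\[
|\{v(\cdot,t)\ge\eta k\}\cap B_{2\rho}|\ge\eta|B_{2\rho}|\qquad\text{for }t_1\le t\le t_1+\eta\,\theta(k)\rho^p .
\]
\end{lemma}

\begin{proof}
By Remark~\ref{R:scaling} we may assume $\rho=k=b(1)=1$. Use $\vp(s)=(1-s)_+$ and a cutoff function between $B_1$ and $B_2$. The integral $y:=\int H(v)\z^p\dx$ satisfies $y(t_1)\ge c$ and $y'\ge-\gm$. Hence $y\ge c/2$ for a time $c/(2\gm)$. The claim follows because $H(s)\le\gm(s\wedge1)^{q_-}$.
\end{proof}

The second lemma turns positivity in measure, known at all times, into a pointwise bound. Its proof adapts an argument of Chen and DiBenedetto \cite{CD}, and works in all diffusion regimes.

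\begin{lemma}\label{L:point}
Let $\al\in(0,1)$ and $B_{4\rho}\subset B$. Suppose that
\[
|\{v(\cdot,t)\ge k\}\cap B_\rho|\ge\al|B_\rho|\qquad\text{for all }t\in[t_1,t_2].
\]
There are $\eta\in(0,1)$ and $\gm$, depending only on the data and $\al$, such that
\[
v\ge\eta k\qquad\text{a.e.~in }B_{2\rho}\times\big(t_1+\gm\,\theta(k)\rho^p,t_2\big).
\]
\end{lemma}

\begin{proof}
Let $\rho=1$. Fix a radially non-increasing cutoff function $\z$ between $B_3$ and $B_4$, and put
\[
Y(h,t):=\int_{\{v(\cdot,t)<h\}}\z^p\dx,\qquad 0<h\le k .
\]

\emph{Step 1. There is $\nu>0$ such that $Y(h,\cdot)\le2\nu$ on $(t'-\theta(h),t')$ implies $v\ge\frac h2$ in $B_2\times(t'-\frac12\theta(h),t')$.}

We may assume $h=b(1)=1$. Set
\[
k_n=\tfrac12+2^{-n-1},\qquad Q_n=B_{2+2^{-n}}\times(t'-k_n,t'),\qquad A_n=\{v<k_n\}\cap Q_n .
\]
For $\vp(s)=(k_n-s)_+$, the difference $H(k_n)-H(v)$ vanishes where $v\ge k_n$ and is at most $1$. By \eqref{b} it is at least $c\,2^{-n(q_++1)}$ where $v<k_{n+1}$. Thus \eqref{energy}, multiplied by a cutoff function in time, gives
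\[
\sup_t|A_{n+1}(t)|+\iint_{Q_{n+1}}|D(k_n-v)_+|^p\dx\dd t\le\gm^{n+1}|A_n| ,
\]
where $A_{n+1}(t)$ denotes the time slice. The Sobolev inequality on each slice yields $\int|A_{n+1}(t)|^{1/\kappa}\dd t\le\gm^{n+1}|A_n|$. Therefore $|A_{n+1}|\le\gm^{n+1}|A_n|^{2-1/\kappa}$, and $|A_n|\to0$ if $\nu$ is small.

\emph{Step 2. There are $\eta_o,\epsilon,\tau>0$ such that, if $Y(h,t)\le Y_*$ for $t\ge t'$ with $Y_*\ge2\nu$ and $t'\ge t_1$, then $Y(\eta_oh,t)\le Y_*-\epsilon$ for $t\ge t'+\tau\theta(h)$.}

Again let $h=b(1)=1$. For $\xi\in(0,\frac12)$ take
\[
\vp(s)=\big((s+\xi)^{1-p}-(1+\xi)^{1-p}\big)_+,\qquad Z(t)=\int\big(H(1)-H(v)\big)\z^p\dx .
\]
The last integral in \eqref{energy} is bounded independently of $\xi$. The function $f=\log\frac{1+\xi}{v\wedge1+\xi}$ vanishes on a subset of $B_1$ of measure at least $\al|B_1|$. Poincar\'e's inequality on the balls $B_r$, $3\le r\le4$, integrated in $r$, gives $\int f^p\z^p\dx\le\gm\int|Df|^p\z^p\dx$. Hence
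\[
Z'(t)\le-c\,\Big(\log\frac1{2\xi}\Big)^p\,Y(\xi,t)+\gm .
\]
Fix $\xi$ so small that $Z'\le-1$ whenever $Y(\xi,t)>\nu$. At all other times,
\[
Z(t)\le\big(H(1)-H(\xi)\big)Y(1,t)+H(\xi)Y(\xi,t)\le H(1)Y_*-H(\xi)\nu=:Z_* .
\]
So $Z'\le-1$ whenever $Z>Z_*$. Since $H(1)\le\xi^{1-p}$, it follows that $Z\le Z_*$ for $t\ge t'+\tau$, where $\tau=\xi^{1-p}|B_4|$. For such $t$,
\[
H(1)\,Y(\eta_o,t)\le Z_*+H(\eta_o)|B_4| .
\]
By \eqref{b} we have $H(\xi)\ge\vp(\xi)b(\xi)\ge c(\xi)$ and $H(\eta_o)\le\gm\xi^{1-p}\eta_o^{q_-}$. A small $\eta_o$ proves the claim.

Starting from $h=k$ and $Y_*=|B_4|$, at most $|B_4|/\epsilon+1$ applications of Step~2 bring us to the situation of Step~1. Each waiting time is at most $\gm\theta(k)$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}

\subsection{The Proof Begins}\label{S:begins}
The theorem rests on the following one-scale estimate. For $\varsigma\in(0,1]$ put
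\[
\Psi(\mu):=\int_0^\mu(1\wedge|s|)^{\varsigma-1}\dd s .
\]
This is a continuous, strictly increasing function on $\rr$.

\begin{proposition}\label{P:main}
Let $p>\frac{2N}{N+1}$. There is $\varsigma\in(0,1]$, depending only on the data, with the following property. Let $\mu\in\rr$ and $0<\eps\le\frac12$, and let $v\in\cS(b_\mu,1)$ in $B_{16}\times(0,T]$ have a source of strength $\eps^{p-1}$. Then $v\ge\lm$ a.e.~in $B_1\times(T_o,T)$, where $\lm\in(0,1]$ and $T_o$ satisfy
\[
\Psi(\mu)-\Psi(\mu-\lm)\ge c\,\eps,\qquad T_o\le\gm(1+|\mu|)^q\eps^{-\gm}.
\]
\end{proposition}

Let us first deduce Theorem~\ref{T1}. The class \eqref{eq}--\eqref{structure} is invariant under $u\mapsto-u$. It is also invariant under multiplying $u$ by a positive constant and dilating time accordingly. So it suffices to find a neighborhood of $(x_o,t_o)$ in which $u\le k_o+1$, where $k_o:=g(x_o,t_o)+1$.

Choose $R>0$ and $\tau\in(0,t_o)$ such that $g\le k_o$ for $|x-x_o|<R$ and $|t-t_o|\le\tau$. Let $t^*=\min\{t_o+\tau,T\}$, and set
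\[
\rho_j=16^{-j},\qquad\eps_j=\min\big\{\tfrac12,\dl(\rho_j)^{\frac1{p-1}}\big\}.
\]
Since $\dl(\rho)\le\gm\dl(\rho_j)$ for $\rho_{j+1}\le\rho\le\rho_j$, condition \eqref{W} gives $\sum\eps_j=\infty$. The sum still diverges when restricted to the indices with $\eps_j\ge j^{-2}$, which we call good.

Suppose that $16\rho_j<R$, $t_j\ge t_o-\tau$, $\mu_j\ge k_o+1$, and
\[
u\le\mu_j\quad\text{a.e.~in }\big(E\cap B_{16\rho_j}(x_o)\big)\times(t_j,t^*).
\]
If $j$ is good, apply Propositions~\ref{P:energy} and \ref{P:main}, rescaled by $\rho_j$. We obtain the same bound with index $j+1$, where $\mu_{j+1}\ge\mu_j-1$ and
\[
\Psi(\mu_{j+1})\le\Psi(\mu_j)-c\,\eps_j,\qquad t_{j+1}\le t_j+\gm(1+|\mu_j|)^qj^{2\gm}\rho_j^p .
\]
If $j$ is not good, we keep $\mu_j$ and $t_j$.

Start at an index $j_o$ with $\mu_{j_o}=\max\{\|u\|_\infty,k_o+1\}$ and $t_{j_o}=t_o-\tau$. The numbers $\mu_j$ remain in $[k_o,\mu_{j_o}]$. Hence, for large $j_o$, the waiting times add up to less than $\tau/2$. Since $\sum\eps_j$ diverges over the good indices, $\mu_j<k_o+1$ after finitely many steps. All choices depend only on the quantities listed in Theorem~\ref{T1}, which is thereby proved.

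The next three subsections establish Proposition~\ref{P:main}.

\subsection{Transport of Mass to Low Levels}\label{S:mass}

\begin{lemma}\label{L:mass}
Let $p-1<Q<\kappa(p-1)$, $\Lambda\ge1$, and $K=2^J$ with an integer $J\ge1$. Assume $b(1)=1$ and
\begin{equation}\label{growth}
b(s)\ge\Lambda^{-1}s^Q\quad\text{for }0\le s\le1,\qquad b(s)\le\Lambda s^Q\quad\text{for }1\le s\le K .
\end{equation}
Let $v\in\cS(b,K)$ in $B_{16}\times(0,T]$ have a source of strength $\dl=K^{1-p}$. Then $v\ge\eta$ a.e.~in $B_1\times(\gm,T)$. The constants $\eta>0$ and $\gm$ depend on the data, $Q$ and $\Lambda$, but not on $K$.
\end{lemma}

\begin{proof}
Fix $\sig\in(0,1)$ so small that
\[
3\nu:=p-1-\sig-\tfrac Q\kappa>0,\qquad P:=(1+\sig)(p-1)\le(1-\sig)Q,\qquad\tfrac{2p\sig\kappa}{\kappa-1}\le q_- .
\]
Put $\ell=p/\sig$. Let $\lm\in(0,1)$ be a small number to be chosen, and let $\al:=\lm^Q$.

For $0\le j\le J$ set $k_j=2^{J-j}$. Choose $c_o$ with $c_o\sum_{i\ge0}2^{-i\nu/\ell}=\frac12$. Define radii and thresholds by $r_0=1$, $r_1=2$, $m_1=\al$ and
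\[
r_{j+1}=r_j+c_ok_j^{-\nu/\ell},\qquad m_{j+1}=m_j-c_o\al k_j^{-\nu}\qquad(1\le j\le J).
\]
Then $r_j\le3$ and $\frac\al2\le m_j\le\al$. Let $\z_j$ be the standard cutoff function between $B_{r_j}$ and $B_{r_{j+1}}$. We use the admissible functions
\[
\vp_j(s)=\Big(1+\big(1+\tfrac s\lm\big)^{-\sig}\Big)\min\Big\{1,\,2\big(1-\tfrac s{k_j}\big)_+\Big\},
\]
and set $y_j(t):=\int H_j(v)\z_j^\ell\dx$. Note that $b(s\wedge\frac12k_j)\le H_j(s)\le2b(s\wedge k_j)$.

\emph{Step 1. The differential inequality.}
For a given $j$, let $z=1+(v\wedge k_j)/\lm$ and
\[
\mathcal G_j=\big\|z^{p-1-\sig}\z_j^\ell\big\|_{L^\kappa},\qquad\mathcal E_j=\|D\z_j\|_\infty^p\int z^P\z_j^{\ell-p}\dx .
\]
Where $v<k_j$ we have $|\vp_j'(v)|\ge\sig\lm^{-1}z^{-1-\sig}$. So the last term of \eqref{energy}, with $\z=\z_j^{\ell/p}$, is at most $\gm\lm^{p-1}\mathcal E_j$. By the Sobolev inequality for $z^{(p-1-\sig)/p}\z_j^{\ell/p}$, the gradient term of \eqref{energy} is at least $\lm^{p-1}(c\,\mathcal G_j-\gm\mathcal E_j)$.

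For $j=0$ we also have $|\vp_0'|\ge2/K$ on $(\frac K2,K)$, and $K^{p-1}\le\gm\lm^{p-1}z^P$ where $v>\frac K2$. Thus \eqref{cap} with $f(s)=(\frac{2s}K-1)_+$ shows that the gradient term is at least $c\,\dl K^{p-1}-\gm\lm^{p-1}\mathcal E_0$. Altogether,
\begin{equation}\label{ode}
y_j'\ge\lm^{p-1}\big(c\,\mathcal G_j-\gm\mathcal E_j\big),\qquad y_0'\ge c\,\dl K^{p-1}+\lm^{p-1}\big(c\,\mathcal G_0-\gm\mathcal E_0\big).
\end{equation}

Now let $j<J$, and consider a time at which $y_{j+1}\le\al$. Since $\z_{j+1}=1$ on $B_{r_{j+1}}$, the bounds on $H_{j+1}$ and \eqref{b} give
\begin{equation}\label{mass}
y_j\le2\int_{B_{r_{j+1}}}b(v\wedge k_j)\dx\le\gm\al .
\end{equation}
Moreover $b(\lm)\ge\al/\Lambda$, and $(s/\lm)^{q_-}\le\gm\,b(s)/b(\lm)$ for $s\ge\lm$. Hence $\int_{B_{r_{j+1}}}z^{q_-}\dx\le\gm$. Write
\[
z^P\z_j^{\ell-p}=\big(z^{p-1-\sig}\z_j^\ell\big)^{1-\sig}z^{\sig(2p-1-\sig)} .
\]
H\"older's inequality with exponent $\frac\kappa{1-\sig}$ and the choice of $\sig$ give $\mathcal E_j\le\gm\|D\z_j\|_\infty^p\mathcal G_j^{1-\sig}$. By Young's inequality, at such a time \eqref{ode} becomes
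\begin{equation}\label{ode2}
y_0'\ge c-\gm\lm^{p-1}\quad\text{if }j=0,\qquad y_j'\ge\lm^{p-1}\big(c\,\mathcal G_j-\gm k_j^\nu\big)\quad\text{if }j\ge1 .
\end{equation}

\emph{Step 2. Mass enters at the top.}
Suppose $y_1<\al$ on some interval. For small $\lm$, \eqref{ode2} gives $y_0'\ge c/2$ there, while $0\le y_0\le\gm\al$. So the interval has length at most $\gm\al$.

\emph{Step 3. Mass descends.}
Let $1\le j<J$. Suppose that $y_j(t_1)\ge m_j$, and that $y_{j+1}<m_{j+1}$ on $[t_1,t_2]$. Consider a time in this interval at which $y_j\ge\frac12(m_j+m_{j+1})$, and let $A=\{v>\frac14k_j\}\cap B_{r_{j+1}}$. We have $\vp_j=\vp_{j+1}$ on $[0,\frac14k_j]$ and $\z_j\le\z_{j+1}$. Therefore
\[
\tfrac12c_o\al k_j^{-\nu}\le y_j-y_{j+1}\le2b(k_j)\int_A\z_j^\ell\dx .
\]
On the other hand, $|A|\le\gm\al/b(k_j)$ by \eqref{mass}. H\"older's inequality and \eqref{growth} now yield
\[
\mathcal G_j\ge\Big(\frac{k_j}{4\lm}\Big)^{p-1-\sig}|A|^{\frac1\kappa-1}\int_A\z_j^\ell\dx\ge c\Big(\frac{k_j}\lm\Big)^{p-1-\sig}k_j^{-\nu}\Big(\frac\al{b(k_j)}\Big)^{\frac1\kappa}\ge c\,\lm^{-3\nu}k_j^{2\nu}.
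\]
For small $\lm$, \eqref{ode2} gives $y_j'\ge c\,\lm^{p-1-3\nu}k_j^{2\nu}$. Consequently $y_j$ increases at this rate throughout $[t_1,t_2]$. By \eqref{mass},
\[
t_2-t_1\le\gm\al\,\lm^{1-p+3\nu}k_j^{-2\nu}.
\]
We add these bounds over $j$ and include Step~2. It follows that every interval of length
\[
\tau:=\gm\al\,\lm^{1-p+3\nu}
\]
contains a time at which $y_J\ge m_J\ge\frac\al2$.

\emph{Step 4. Mass stays at the bottom.}
Recall that $k_J=1$. By \eqref{growth} and \eqref{b} we have $(v\wedge1)^Q\le\gm H_J(v)$. Since $\ell-p\ge\ell P/Q$, H\"older's inequality gives
\begin{equation}\label{bottom}
\mathcal E_J\le\gm+\gm\lm^{-P}y_J^{P/Q}\le\gm\qquad\text{whenever }y_J\le\al .
\end{equation}
At such times $y_J'\ge-\gm\lm^{p-1}$ by \eqref{ode}. Over a time $\tau$ this allows a loss of at most $\gm\al\lm^{3\nu}$, which is below $\frac\al4$ for small $\lm$. We fix $\lm$ accordingly.

Thus $y_J(t)\ge\frac\al4$ for every $t>\tau$. Since $H_J(s)\le\gm(s\wedge1)^{q_-}$, we obtain $|\{v(\cdot,t)\ge c\}\cap B_3|\ge c$ for all these times. Lemma~\ref{L:point} completes the proof.
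\end{proof}

\subsection{Crossing the Level Zero}
When $q\ge\kappa(p-1)$ and $\mu$ is close to $0$, condition \eqref{growth} fails for $b_\mu$ on the range of levels we need. In this case a bound by some power of $\eps$ will suffice. The proof uses a form of local clustering, an idea from \cite{DGV}.

\begin{lemma}\label{L:cross}
Let $q>\max\{1,p-1\}$ and $0<\eps\le\frac12$. Let $v\in\cS(b_\mu,1)$ in $B_{16}\times(0,T]$ have a source of strength $\eps^{p-1}$. There is $\Gamma\ge1$, depending only on the data, such that $|\mu|\le\eps^\Gamma$ implies $v\ge\eps^\Gamma$ a.e.~in $B_1\times(2,T)$.
\end{lemma}

\begin{proof}
Put $\sig=\frac12\min\{1,p-1\}$, $e=\frac{p-1-\sig}{q-\sig}\in(0,1)$ and $\ell=\frac p{1-e}$. Let
\[
\al=c_1\eps^{(p-1)/e},\qquad h=c_2\al^2,
\]
with small constants $c_1,c_2$. We take $\Gamma$ so large that $|\mu|\le h$.

Let $\z$ be the standard cutoff function between $B_1$ and $B_2$. Take $\vp(s)=(s+h)^{-\sig}-(1+h)^{-\sig}$, write $w=v+h$, and set
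\[
Y=\int H(v)\z^\ell\dx,\qquad\mathcal D=\int w^{-1-\sig}|Dv|^p\z^\ell\dx,\qquad\mathcal R=\int w^{p-1-\sig}\z^{\ell-p}\dx .
\]
We have $b_\mu'(s)\le q(s+h)^{q-1}$, and $H(s)\ge\vp(\frac s2)b_\mu(\frac s2)\ge c\,s^{q-\sig}$ for $s\ge h$. Hence
\[
H(v)\le\gm w^{q-\sig}\le\gm'\big(H(v)+h^{q-\sig}\big).
\]
From \eqref{energy}, \eqref{cap} and H\"older's inequality we get
\begin{equation}\label{Y}
Y'\ge c\,\mathcal D-\gm\mathcal R,\qquad\mathcal D\ge c\,\eps^{p-1}-\gm\mathcal R,\qquad\mathcal R\le\gm\big(Y+h^{q-\sig}\big)^e .
\end{equation}
For small $c_1$, this gives $Y'\ge c\,\eps^{p-1}$ whenever $Y\le\al$. Therefore $\al\le Y(t)\le\gm$ for all $t\ge1$.

\emph{Step 1. Clustering.}
Fix $t'\in(2,T]$, and let $L\ge1$ be a constant to be chosen. Put $\tau_o=h^{q+1}/L$. For $0<\tau\le\tau_o$ and dyadic $k\in[h,\frac12]$, define
\[
\rho(k,\tau):=\big(L\tau k^{p-1-q}\big)^{\frac1p}\le h .
\]
Let $0<\tau_1<\tau_o$. Suppose that for all $\tau\in[\tau_1,\tau_o]$ and all such $k$, the set $\{v(\cdot,t'-\tau)>k\}$ fills at most half of every ball $B'$ of radius $\rho(k,\tau)$ centered in $B_2$. Then, at the time $t'-\tau$, Poincar\'e's inequality gives
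\[
k^{q-\sig}\,|\{v\ge2k\}\cap B'|\le\gm L\tau\int_{B'\cap\{k<v<2k\}}w^{-1-\sig}|Dv|^p\dx .
\]
Cover $\{\z\ge2h\}$ by such balls, centered in this set and with bounded overlap. On each of them $\z$ varies by a factor of at most $3$. The sets $\{\z<2h\}$ and $\{v<4h\}$ contribute at most $\gm h^{1/2}$ to $Y$. Summing over the balls and over $k$, we find
\[
Y\le\gm L\tau\,\mathcal D+\gm h^{1/2}\le\gm L\tau\,\mathcal D+\tfrac12Y
\]
for small $c_2$. Moreover $Y/(L\tau)\ge\al/h\ge1/c_2$, and $\mathcal R\le\gm$. So \eqref{Y} yields $Y'\ge c\,Y/(L\tau)$ at the time $t'-\tau$, for a.e.~$\tau\in[\tau_1,\tau_o]$. Integrating,
\[
\gm\ge Y(t'-\tau_1)\ge\al\,(\tau_o/\tau_1)^{c/L}.
\]
This is false for $\tau_1=\eps^{\Gamma_1}$, with $\Gamma_1$ depending only on the data and $L$.

Hence there are $\tau\in[\tau_1,\tau_o]$, $k\in[h,\frac12]$ and $x_1\in B_2$ such that, with $\rho=\rho(k,\tau)\ge\tau_1^{1/p}$,
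\[
|\{v(\cdot,t'-\tau)>k\}\cap B_\rho(x_1)|\ge\tfrac12|B_\rho| .
\]

\emph{Step 2. Expansion.}
By \eqref{bmu}, $\theta(s)\simeq s^{q+1-p}$ for $s\ge|\mu|$. In particular $\theta(k)\rho^p\ge cL\tau$. We fix $L$ so large that the conclusion of Lemma~\ref{L:time} holds on all of $[t'-\tau,t']$. With $\eta$ from that lemma and $0<\xi\le\eta$, this is the case $i=1$ of the statement
\begin{equation}\label{stage}
|\{v(\cdot,t)\ge\xi^ik\}\cap B_{2^i\rho}(x_1)|\ge\eta|B_{2^i\rho}|\qquad\text{for }t'-(\tfrac12+2^{-i})\tau\le t\le t' .
\end{equation}
Suppose \eqref{stage} holds, $2^i\rho<3$ and $\xi^ik\ge|\mu|$. If $\xi$ is small, Lemma~\ref{L:point} gives $v\ge\xi^{i+1}k$ in $B_{2^{i+1}\rho}(x_1)$ after a waiting time of at most
\[
\gm\,\theta(\xi^ik)(2^i\rho)^p\le\gm\big(2^p\xi^{q+1-p}\big)^iL\tau\le2^{-i-1}\tau .
\]
So \eqref{stage} holds for $i+1$.

After at most $\gm\log\frac1\eps$ steps the radius reaches $3$, and the ball contains $B_1$. All levels used are at least $\eps^\Gamma$, with $\Gamma$ depending only on the data. Thus the requirement $\xi^ik\ge|\mu|$ is met when $|\mu|\le\eps^\Gamma$. We conclude that $v\ge\eps^\Gamma$ in $B_1\times(t'-\frac12\tau_1,t')$. Since $t'$ is arbitrary, the lemma follows.
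\end{proof}

\subsection{The Proof Concluded}
We now prove Proposition~\ref{P:main}. Let $K=2^J$ satisfy $\frac K2<\frac1\eps\le K$. For $0<k\le1$ put $\bar k=k/K$. By Remark~\ref{R:scaling}, $(v\wedge k)/\bar k$ belongs, after a change of time, to $\cS(b,K)$ with $b(s)=b_\mu(\bar ks)/b_\mu(\bar k)$. It has a source of strength $K^{1-p}$. Whenever this $b$ satisfies \eqref{growth}, Lemma~\ref{L:mass} gives
\begin{equation}\label{result}
v\ge c\,\eps k\qquad\text{a.e.~in }B_1\times\big(\gm\theta(\bar k),T\big).
\end{equation}
Here $\theta(\bar k)=b_\mu(\bar k)\bar k^{1-p}\le\gm(1+|\mu|)^q(\eps k)^{-p}$.

\emph{Case 1: $q<\kappa(p-1)$.} Since $\kappa(p-1)>1$, we can fix $Q$ with $\max\{q_+,p-1\}<Q<\kappa(p-1)$. Then \eqref{growth} follows from \eqref{b}. We take $k=1$, $\varsigma=1$ and $\lm=c\,\eps$.

\emph{Case 2: $q\ge\kappa(p-1)$.} Now $q>\max\{1,p-1\}$. Fix $Q$ with $\max\{1,p-1\}<Q<\kappa(p-1)$, take $\Gamma$ from Lemma~\ref{L:cross}, and set
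\[
\vartheta=\frac{Q-1}{q-1}\in(0,1),\qquad\varsigma=\frac\vartheta\Gamma .
\]
If $|\mu|\le\eps^\Gamma$, Lemma~\ref{L:cross} allows $\lm=\eps^\Gamma$ and $T_o=2$. Then $\Psi(\mu)-\Psi(\mu-\lm)\ge c\,\lm^\varsigma\ge c\,\eps$.

If $|\mu|>\eps^\Gamma$, choose $k=\min\{1,|\mu|\eps^{-\vartheta}\}\ge\eps^\Gamma$. Then $\bar k\le|\mu|$, so $b(s)\simeq s$ for $s\le1$ by \eqref{bmu}. For $1\le s\le K$ we have $\bar ks/|\mu|\le(s/K)K^\vartheta\le s^\vartheta$, and hence
\[
b(s)\le\gm\,s\,(1+s^\vartheta)^{q-1}\le\gm s^Q .
\]
Thus \eqref{growth} and \eqref{result} hold.

Put $m=1\wedge|\mu|$. Since $\eps\le m^{1/\Gamma}$, we have $k\ge m^{1-\varsigma}$ and $\eps\le m^\varsigma$. So we may take $\lm=c\,\eps\,m^{1-\varsigma}$, and $\lm\le m$. It follows that
\[
\Psi(\mu)-\Psi(\mu-\lm)\ge\lm\,(2m)^{\varsigma-1}\ge c\,\eps .
\]
This proves Proposition~\ref{P:main}, and with it Theorem~\ref{T1}.\qed

\subsection{Proof of Theorem~\ref{T3}}
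Let $v\in\cS(b,1)$, with $b(1)=1$, have a source of strength $\dl>0$. Use the notation of Section~\ref{S:mass} with $J=0$, with $\sig=\frac12\min\{1,p-1\}$, and with any $Q\ge\max\{q_+,\frac P{1-\sig}\}$. The estimates \eqref{ode} and \eqref{bottom} do not use the restriction $Q<\kappa(p-1)$. They give
\[
y_0'\ge c\,\dl-\gm\lm^{p-1}\qquad\text{whenever }y_0\le\lm^Q .
\]
For $\lm$ small in terms of $\dl$, we obtain $y_0\ge\lm^Q$ after a time $\gm(\dl)$. Lemma~\ref{L:point} then gives $v\ge c(\dl)$ in $B_1$ after a further time $\gm(\dl)$.

Now repeat the iteration of Section~\ref{S:begins} along radii with $\rho_{j+1}\le\rho_j/16$ and $\dl(\rho_j)\ge\dl>0$. Each step lowers $\mu_j$ by $c(\dl)$, and the waiting times are summable.\qed

\section{Proof of Theorem~\ref{T2}}

Let $1<p\le\frac{2N}{N+1}$, so that $p<2\le N$. Until the end of the proof we take $q=1$. Set
\[
n:=\frac{N-p}{p-1},\qquad\om:=n-N .
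\]
Our assumption on $p$ means exactly that $\om\ge0$. Note that $(n+1)(p-1)=N-1$.

\subsection{A Barrier That Hides a Hole}
For $r>0$ define
\[
S(r):=\frac{r^{-\om}}\om\quad\text{if }\om>0,\qquad S(r):=\log\frac1r\quad\text{if }\om=0 .
\]
In both cases $S'(r)=-r^{-\om-1}$, and $S(r)\to\infty$ as $r\downarrow0$. Let $\eta>0$, with $\eta\le1$ if $\om=0$. For $t\le0$ put
\[
m:=1+\eta(2-p),\qquad\Sigma(t):=\big(1-n^{p-1}t\big)^{\frac1m}\ge1 .
\]

\begin{lemma}\label{L:barrier}
There exist a measurable coefficient $a_*(|x|,t)$ with $|\log a_*|\le\gm_o\eta$, where $\gm_o=\gm_o(N,p)$, and a locally Lipschitz super-solution $w$ of
\[
\pl_tw-\dvg\big(a_*|Dw|^{p-2}Dw\big)=0\qquad\text{in }(\rr^N\setminus\{0\})\times(-\infty,0],
\]
such that, with $r=|x|$,
\begin{equation}\label{wbounds}
1\le\frac{r^n\,w(x,t)}{\max\{|S(r)|,\Sigma(t)\}^\eta}\le1+\eta .
\end{equation}
\end{lemma}

\begin{proof}
Define two functions $V$ and $J$ of $(S,t)$ by
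\[
(V,J):=\begin{cases}
\Big(S^\eta\big[1+\eta-\eta(\Sigma/S)^m\big],\ S^{\eta(p-1)}\Big),&S\ge\Sigma,\\[4pt]
\Big(\Sigma^\eta,\ \Sigma^{\eta(p-1)}\big[1+\eta-\eta S/\Sigma\big]\Big),&|S|\le\Sigma,\\[4pt]
\Big(|S|^\eta,\ (1+2\eta)|S|^{\eta(p-1)}\Big),&S\le-\Sigma .
\end{cases}
\]
The third zone occurs only if $\om=0$. Both functions are continuous and locally Lipschitz. Set $w:=r^{-n}V$. Then \eqref{wbounds} holds.

We claim that
\begin{equation}\label{VJ}
V_t\ge n^{p-1}J_S\qquad\text{a.e.}
\end{equation}
Observe that $\eta-m=\eta(p-1)-1$. In the first zone,
\[
V_t=n^{p-1}\eta\,S^{\eta-m},\qquad J_S=(p-1)\eta\,S^{\eta-m},
\]
and $p-1\le1$. In the second zone,
\[
V_t=-n^{p-1}\tfrac\eta m\,\Sigma^{\eta-m},\qquad J_S=-\eta\,\Sigma^{\eta-m},
\]
and $m\ge1$. In the third zone, $V_t=0$ and $J_S\le0$. This proves \eqref{VJ}.

Next, $-w_r=r^{-n-1}(nV+r^{-\om}V_S)$. The ratio $r^{-\om}V_S/V$ lies in $[0,\gm\eta(1+m)]$ in the first zone, vanishes in the second, and lies in $[-\eta,0]$ in the third. In the last case $\eta\le1\le n/2$. Hence $w_r<0$, and we may define
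\[
a_*:=\frac{n^{p-1}J}{r^{N-1}|w_r|^{p-1}}=\frac J{V^{p-1}}\Big(1+\frac{r^{-\om}V_S}{nV}\Big)^{1-p}.
\]
Since $(1+\eta)^{1-p}\le J/V^{p-1}\le1+2\eta$, we get $|\log a_*|\le\gm_o\eta$. Finally, in the sense of distributions,
\[
r^{N-1}\Big[\pl_tw-\dvg\big(a_*|Dw|^{p-2}Dw\big)\Big]=r^{N-1}w_t+n^{p-1}\pl_rJ=r^{-\om-1}\big(V_t-n^{p-1}J_S\big)\ge0 .\qedhere
\]
\end{proof}

At time $0$ the barrier is smaller at $r=1$, relative to its value at $r=\rho$, than the stationary solution $r^{-n}$. The gain is a factor of order $S(\rho)^{-\eta}$, which tends to zero with $\rho$.

\subsection{Stability}
We work on the time interval $(-1,1)$. Fix a smooth function $g$ with $0\le g\le1$, such that $g=1$ on $B_{1/2}\times[-\frac12,1]$, and $g=0$ for $|x|\ge1$ and for $t=-1$. Fix also $\bar\eta>0$.

A \emph{pair} $(E,a)$ consists of an open set $E=B_1\setminus F$, with $F\subset\overline B_{1/4}$ compact, and a measurable coefficient with $|\log a|\le\gm_o\bar\eta$. Its \emph{solution} is the weak solution of
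\[
\pl_tu-\dvg\big(a|Du|^{p-2}Du\big)=0\quad\text{in }E\times(-1,1),\qquad u=g\quad\text{on the parabolic boundary},
\]
extended by $g$ outside $E$. It exists and is unique by the theory of monotone operators \cite{Li}, and the comparison principle holds. Thus $0\le u\le1$. Testing with $u-g$ gives $\iint|Du|^p\dx\dd t\le\gm$, uniformly over all pairs.

Bounded solutions are locally H\"older continuous in $E\times(-1,1)$, with constants that do not depend on the pair; see \cite{CD} or \cite[Chapter~IV, Theorem~1.1]{DB}.

\begin{lemma}\label{L:stable}
Let $u$ and $u'$ be the solutions of the pairs $(E,a)$ and $(E',a')$. Let $\mathcal K$ be a compact subset of $(E\cap E')\times(-1,1)$ whose distance from the parabolic boundaries of both cylinders is at least $d_o>0$.
\begin{itemize}
\item[(a)] If the pairs coincide outside $B_r$, then $\sup_{\mathcal K}|u-u'|\to0$ as $r\downarrow0$. The convergence is uniform over all such pairs, for fixed $d_o$.
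\item[(b)] If $E'=E$, the pair $(E,a)$ is fixed, and $a'\to a$ a.e., then $\sup_{\mathcal K}|u-u'|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
By equicontinuity it suffices to show that $\sup_t\int|u-u'|^2\dx\to0$. For (a), let $\z$ vanish on $B_{2r}$ and equal $1$ outside $B_{3r}$, with $|D\z|\le1/r$. Test both equations with $(u-u')\z$. By monotonicity,
\[
\sup_t\int|u-u'|^2\z\dx\le\gm\iint\big(|Du|^{p-1}+|Du'|^{p-1}\big)|D\z|\dx\dd t\le\gm r^{\frac Np-1}.
\]
The ball $B_{3r}$ contributes at most $\gm r^N$. For (b), test with $u-u'$. The resulting bound is $\gm\,\big\||a-a'|\,|Du|^{p-1}\big\|_{L^{p/(p-1)}}$, which tends to zero by dominated convergence.
\end{proof}

\subsection{Inserting One Hole}
A hole of relative radius $\rho$ contributes about $\rho^n$ to Wiener's integral. The next lemma inserts such a hole at a much smaller cost for the solution. Here $\eta\le\bar\eta$ is as in Lemma~\ref{L:barrier}.

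\begin{lemma}\label{L:hole}
Let $(E,a)$ be a pair with solution $u$. Suppose that $B_{r_o}\subset E$ and $a=1$ for $|x|<r_o$, where $r_o\le\frac14$. Let $0<\rho<\frac12$ satisfy $S(\rho)>1$. Then there exist a point $x_*$ with $0<|x_*|<\frac12r_o$ and a function
\[
\psi\in C_o^\infty\big((B_{r_o}\setminus\{0\})\times(-1,1)\big),\qquad|\log(1+\psi)|\le\gm_o\eta,
\]
such that the solution $u'$ of the pair $\big(E\setminus\overline B_{\rho|x_*|}(x_*),\,a+\psi\big)$ satisfies
\begin{equation}\label{increment}
u'(0,0)\le u(0,0)+C_\eta\,\rho^nS(\rho)^{-\eta}.
\end{equation}
The constant $C_\eta$ depends only on $N$, $p$ and $\eta$.
\end{lemma}

\begin{proof}
Let $\epsilon_o=\rho^nS(\rho)^{-\eta}$ and $\mu=u(0,0)$. We shall choose a time $\tau_o$, then a radius $R$, and finally $x_*$. We write
\[
r=|x-x_*|,\qquad r_*=\rho|x_*|,\qquad\mathcal A=\{r_*<r<R\},\qquad E'=E\setminus\overline B_{r_*}(x_*).
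\]

\emph{Step 1. The new coefficient.}
Let $\gm_1=\gm_1(N,p)\ge1$ be the constant in \eqref{h} below, and put $M=\gm_1\epsilon_o$. Rescale the objects of Lemma~\ref{L:barrier} by
\[
\widehat w(x,t)=M\,w\Big(\frac{x-x_*}{|x_*|},\frac{M^{p-2}t}{|x_*|^p}\Big),\qquad\widehat a(x,t)=a_*\Big(\frac r{|x_*|},\frac{M^{p-2}t}{|x_*|^p}\Big).
\]
Then $\widehat w$ is a super-solution for the coefficient $\widehat a$. Let $-\tau<0$ be the time at which the rescaled $\Sigma$ equals $S(\rho)$. Thus $\tau$ is a multiple of $|x_*|^p$, with a factor independent of $x_*$. By \eqref{wbounds},
\begin{equation}\label{what}
\widehat w\ge1\ \text{ on }\{r=r_*\},\qquad\widehat w(x,-\tau)\ge\gm_1\Big(\frac{r_*}r\Big)^n,\qquad\widehat w(0,0)\le\gm(\eta)\,\epsilon_o .
\end{equation}
Define $a'=\widehat a$ in $\mathcal A\times(-\tau,0)$ and $a'=a$ elsewhere. Let $u''$ be the solution of $(E',a')$.

\emph{Step 2. The choice of scales.}
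By continuity, choose $\tau_o\in(0,\frac12)$ and $r_1<\frac12r_o$ such that $u\le\mu+\epsilon_o$ on $\overline B_{r_1}\times[-\tau_o,0]$. Next choose $R<\frac12r_1$ so small that the following two conditions hold. First,
\[
\gm_1\big(R^p/\tau_o\big)^{\frac1{p-1}}\le\epsilon_o .
\]
Second, for every pair $(E,\widetilde a)$ with $\widetilde a=a$ outside $B_{2R}$, the solution is at most $\mu+2\epsilon_o$ on $\overline B_{r_1}\times[-\tau_o,0]$. This is possible by Lemma~\ref{L:stable}(a).

The pairs $(E,a')$ and $(E',a')$ coincide outside $B_{2|x_*|}$. By Lemma~\ref{L:stable}(a) again, we can finally take $|x_*|<\frac12R$ so small that $\tau\le\frac12\tau_o$ and
\begin{equation}\label{outer}
u''\le\mu+3\epsilon_o\qquad\text{on }\{r=R\}\times[-\tau_o,0].
\end{equation}

\emph{Step 3. Before the time $-\tau$.}
In $\mathcal A\times(-\tau_o,-\tau)$ we have $a'=1$. In the spirit of \cite{KL} we use the function
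\[
h(r)=\int_r^R\Big(\big(2n\,r_*^n\big)^{p-1}+\frac{2s^N}{N\tau_o}\Big)^{\frac1{p-1}}s^{-n-1}\dd s .
\]
It satisfies $-\Delta_ph=2/\tau_o$ and $h(r_*)\ge1$. Moreover, for some $\gm_1=\gm_1(N,p)$,
\begin{equation}\label{h}
0\le h(r)\le\gm_1\Big(\frac{r_*}r\Big)^n+\gm_1\Big(\frac{R^p}{\tau_o}\Big)^{\frac1{p-1}}.
\end{equation}
Hence
\[
\mu+3\epsilon_o+h(r)+\frac{-\tau-t}{\tau_o-\tau}
\]
is a super-solution in $\mathcal A\times(-\tau_o,-\tau)$. It dominates $u''$ on the parabolic boundary, by \eqref{outer} and because $u''\le1$. The comparison principle and \eqref{what} give
\[
u''(\cdot,-\tau)\le\mu+4\epsilon_o+\widehat w(\cdot,-\tau)\qquad\text{in }\mathcal A .
\]

\emph{Step 4. After the time $-\tau$.}
In $\mathcal A\times(-\tau,0)$ the function $\mu+4\epsilon_o+\widehat w$ is a super-solution for $a'$. It dominates $u''$ on the parabolic boundary, by Step~3, \eqref{what} and \eqref{outer}. Since $0\in\mathcal A$, comparison gives
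\[
u''(0,0)\le\mu+\big(4+\gm(\eta)\big)\epsilon_o .
\]
By cutting off and mollifying, $a'-a$ is an a.e.~limit of functions $\psi$ as in the statement. Lemma~\ref{L:stable}(b) now yields \eqref{increment}.
\end{proof}

\subsection{The Proof Concluded}
We select sequences $\eta_i\le\bar\eta$ and $\rho_i\in(0,\frac12)$, with $S(\rho_i)>1$, such that
\begin{equation}\label{sums}
\sum_i\rho_i^{\,d(N-p)}=\infty,\qquad\sum_iC_{\eta_i}\rho_i^nS(\rho_i)^{-\eta_i}\le\tfrac14 .
\end{equation}
Both sequences are constant on consecutive blocks, indexed by $l=1,2,\dots$.

For the main statement and for (i), take $d=\frac1{p-1}$, so that $d(N-p)=n$. Take $\bar\eta\le1$ small in terms of $\epsilon$, and use $\eta=\bar\eta/l$ in the $l$-th block. For (ii), where $\om>0$, use $\eta=\bar\eta$ in all blocks, with $n+\om\bar\eta>d(N-p)$.

In both cases $\rho^nS(\rho)^{-\eta}=o(\rho^{d(N-p)})$ as $\rho\downarrow0$. In the $l$-th block choose $\rho$ so small that
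\[
C_\eta\,\rho^nS(\rho)^{-\eta}\le2^{-l-3}\rho^{d(N-p)},
\]
and let the block have length $\lceil\rho^{-d(N-p)}\rceil$. Then \eqref{sums} holds.

Start from the pair $(B_1,1)$, whose solution is $u_0\equiv0$, and from $r_0=\frac14$. Apply Lemma~\ref{L:hole} successively, with parameters $\eta_i$, $\rho_i$ and $r_o=r_{i-1}$. This produces holes $F_i=\overline B_{\rho_i|x_i|}(x_i)$, perturbations $\psi_i$, and pairs $(E_i,a_i)$ whose solutions satisfy $u_i(0,0)\le\frac14$.

After the $i$-th step, pick $y_i\in E_i$ with $0<|y_i|<1/i$ and $u_i(y_i,0)<\frac12$. Then choose
\[
r_i<\tfrac14\min\{|x_i|,|y_i|\}
\]
so small that $\psi_i=0$ for $|x|<r_i$, and that every pair which coincides with $(E_i,a_i)$ outside $B_{r_i}$ has a solution not exceeding $\frac34$ at $(y_i,0)$. The latter is possible by Lemma~\ref{L:stable}(a).

Now define
\[
E:=B_1\setminus\Big(\{0\}\cup\bigcup_iF_i\Big),\qquad a:=1+\sum_i\psi_i .
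\]
The functions $\psi_i$ have disjoint supports, so $(E,a)$ is a pair. It coincides with $(E_i,a_i)$ outside $B_{r_i}$. Hence its solution $u$, which is continuous in $E\times(-1,1)$, satisfies
\[
u(y_i,0)\le\tfrac34<1=g(0,0)\qquad\text{for all }i .
\]
Thus $u$ does not attain its datum at $(0,0)$. When $\eta_i\to0$, the series defining $a$ converges uniformly, so $a$ is continuous.

For $2|x_i|\le r\le4|x_i|$ the hole $F_i$ lies in $\overline B_r$, and therefore $\dl(r)\ge c\,\rho_i^{N-p}$ at the point $x_o=0$. These intervals are disjoint. By \eqref{sums}, $\int_0^1\dl(r)^d\,\frac{\mathrm dr}r=\infty$. Up to a shift in time, this proves the theorem for $q=1$.

For a general $q>0$, let $U=(k+u)^{1/q}$ with a constant $k\ge1$. Then $U$ has the smooth datum $(k+g)^{1/q}$ and does not attain it at $(0,0)$. It solves \eqref{scalar} with the coefficient $a\,(qU^{q-1})^{p-1}$. The ratio of the extreme values of $U^{q-1}$ tends to $1$ as $k\to\infty$. Taking $k$ large and dilating time by a constant factor, we bring this coefficient as close to $a$ as we wish.\qed

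\end{document}
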